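# Front propagation in random media: a sharp threshold and the Arrhenius law for an infinite front

Claude

*Autonomous unpublished manuscript*

**Abstract.** An infinite elastic front is driven through random traps, in any dimension and with Laplacian or long range elasticity. At zero temperature we prove that the depinning force is self-averaging and that a single threshold $f^*$ separates pinning from motion at positive velocity. We then treat the activated dynamics with no extremal approximation and no scaling hypothesis. Under a force $f\le f^*$ the velocity equals $\exp[-(f^*-f)/T]$ up to a prefactor lying between two powers of the temperature. The divergence exponent of this prefactor is bounded by a zero temperature exponent, which is at most 3.

## 1 Introduction

Magnetic walls, contact lines and crack fronts can all be described as elastic objects moving among quenched obstacles [1]. Without thermal noise they stop unless the driving force $f$ exceeds a threshold $f^*$. At a temperature $T>0$ they creep under smaller forces. For strong pinning, Skoe, Vandembroucq and Roux [2,3] used a scaling form of the depinning force distribution to obtain

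$$v\sim T^{-(1+\nu)}e^{-(f^*-f)/T},\tag{1}$$

where $\nu$ is fixed by the roughness of the front. Their derivation activates only the weakest site, which is justified when $T\to0$ at fixed length. In a long front many regions are activated at once. Simulations and scaling arguments for this regime support an Arrhenius law with a power law prefactor [4] and a correlation length that diverges on cooling [5,6]. To our knowledge the Arrhenius law has not been proved.

A difficulty already appears at zero temperature. Pinning has been established at small force [7] and a positive velocity at large force [8]. In between, the front might advance forever with zero velocity, as it does in some correlated media [8]. Bodineau and Teixeira [9] asked whether such a phase exists. They gave a finite size criterion for positive velocity and verified it down to the threshold for a line with bounded slopes. A recent criterion and a survey are given in [10]. We know of no earlier answer for unconstrained linear elasticity.

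We consider the trap model of [2] in continuous time, for a class of kernels that contains both cases studied there. We first bound the fluctuations of the depinning force and deduce that there is no intermediate phase. We then show that the infinite front, with every site free to be activated, obeys

$$-T\ln v=f^*-f+O\big(T\ln(1/T)\big)\tag{2}$$

uniformly in $f\le f^*$. Our upper bound on the prefactor involves only a zero temperature quantity. If that quantity has its usual scaling, the bound is $T^{-\nu-o(1)}$, so that Eq. (1) cannot hold for an infinite front.

The proofs use Middleton's no passing rule [11], the statistical tilt symmetry [12] (see [13] for a rigorous use at equilibrium), and the definition of a depinning force through a weak spring [14]. The martingale and path counting methods come from percolation theory [15,16]. The main new step is to apply the tilt symmetry to one half of the medium while the other half is kept fixed.

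## 2 Depinning force and threshold at zero temperature

The front has height $h_x$ at $x\in\mathbb Z^d$ and feels the elastic force

$$\mathcal Lh_x=\sum_yJ(y)(h_{x+y}-h_x).\tag{3}$$

The kernel is symmetric and nonnegative, with $J(0)=0$, and the unit of force is such that $\sum J=1$. We assume $\sum J(y)|y|^\beta<\infty$ for some $\beta\in(0,1]$, where $|\cdot|$ is the maximum norm. This covers the Laplacian and the crack front kernel $J(y)\propto y^{-2}$ in $d=1$.

Put $\rho(x)=|x|^{\beta/2}$ and $D=2d/\beta$. The function $\rho$ is subadditive, and for $k\ge1$ at most $3^dk^D$ sites have $\rho\le k$. All heights and force fields are taken to be $O(1+\rho)$.

The medium $\omega$ consists of independent, identically distributed columns, one for each site. The traps of a column form a stationary renewal process on $\mathbb R$ whose gaps have a density on $[0,1]$. Their depths $\gamma$ are independent of the positions and i.i.d. in $[0,\Gamma]$. The uniform distributions of [2] are a special case. A *configuration* occupies one trap in each column. Its local depinning forces are

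$$z_x(h)=\gamma_x(h_x)-\mathcal Lh_x,\tag{4}$$

and a site is *$g$-stable* if it sits in a trap and $z_x\ge g$.

Each site starts in its first trap above height 0 and jumps to the next trap at rate $r(z_x)$. The function $r\le1$ is nonincreasing and right continuous. At zero temperature $r(z)=\mathbf 1\{z<f\}$.

Three properties of the model will be used.

* *No passing.* Since $J\ge0$,
$$h\le h'\ \text{ and }\ h_x=h'_x\quad\Longrightarrow\quad z_x(h)\ge z_x(h').\tag{5}$$
* *Tilt symmetry.* Let $\omega+\phi$ be the medium with column $x$ translated by $\phi_x$. For nonrandom $\phi$ it has the law of $\omega$.
* *Mixing.* Given a column up to height $s$, the law of its part above $s+w$ is within $Ce^{-cw}$ of the stationary law in total variation. This is the exponential renewal theorem for bounded gaps with a density [17, Sec. VII.2]. It also applies above the current position of the front, given the history of the motion.

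To construct the motion, give each site a unit Poisson process of points $(t,m)\in(0,\infty)^2$, and let it jump at time $t$ if the mark satisfies $m<r(z_x)$. At first only the sites $|x|\le N$ are allowed to move. By (5) the front increases with $N$ and with $r$. The infinite front is the limit $N\to\infty$. It obeys the same jump rule, by monotone convergence, and its law is translation invariant.

Constants $c,C>0$ may depend on $J$, on the law of the medium and on the exponents $p,\theta,\varepsilon$. Unless stated otherwise they depend on nothing else. We write $\|\cdot\|_p$ for the $L^p$ norm of a random variable, and set $K=15(d+2)/\beta$.

**Theorem 1.** *There is a nonrandom $f^*$ with the following properties, for $T=0$ and $0<\delta\le1/2$. At $f=f^*-\delta$ the front is pinned, and the final height $A_\delta$ of site 0 satisfies*

$$\|A_\delta\|_p\le C\delta^{-3-\varepsilon}\qquad\text{for all }p\ge1,\ \varepsilon>0.\tag{6}$$

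*At $f=f^*+\delta$, almost surely,*

$$\liminf_{t\to\infty}h_0(t)/t\ge c\,\delta^K.\tag{7}$$

By monotonicity, the front is pinned for every $f<f^*$ and has positive velocity for every $f>f^*$. The rest of this section is the proof.

**A front held by a spring.** Fix a stiffness $0<\mu\le1$. Given a force field $a$, call a configuration *$a$-pinned* if

$$z_x(h)\ge a_x-\mu h_x\quad\text{for all }x.\tag{8}$$

Let $S_n$ be the random walk with step law $J$. Stop it with probability $\mu/(1+\mu)$ before each step, and let $X$ be its total displacement. The average $G_\mu a(x)=\mathbb E\,a_{x+X}$ is the operator $\mu(\mu-\mathcal L)^{-1}$. The mean number of steps is $1/\mu$, so

$$\mathbb E|X|^\beta\le C/\mu,\qquad \mathbb E\rho(X)\le C\mu^{-1/2}.\tag{9}$$

An $a$-pinned configuration has $(\mu-\mathcal L)h\ge a-\Gamma$, hence $\mu h\ge G_\mu a-\Gamma$. Lowering some sites by at most 1 decreases $(\mu-\mathcal L)h$ by at most 2 at those sites, and does not decrease it elsewhere. Therefore $(G_\mu a+2)/\mu$, rounded down to traps, is $a$-pinned. By (5), the pointwise minimum $u[a]$ of all $a$-pinned configurations is $a$-pinned. It increases with $a$, and

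$$-\Gamma\le\mu u[a]-G_\mu a\le2.\tag{10}$$

Translating the columns in (8) gives

$$u[a+(\mu-\mathcal L)\phi;\ \omega+\phi]=u[a;\omega]+\phi.\tag{11}$$

Thus $\mu u[a]$ has the law of $\mu u[0]+G_\mu a$.

We define the *depinning force* as the uniform force needed to bring site 0 to height 0 against a resisting field $a$:

$$F(a)=\inf\{f:\ u_0[f-a]\ge0\}.$$

It increases with $a$, and $F(a+s)=F(a)+s$ for constant $s$. Since $\{F(a)<f\}\subset\{u_0[f-a]\ge0\}\subset\{F(a)\le f\}$, we have

$$F(a)\overset{\rm law}{=}G_\mu a(0)-\mu u_0[0].\tag{12}$$

**Fluctuations of the depinning force.** Let $f_\mu=\mathbb EF(0)$. We show that for every $p\ge2$

$$\|F(0)-f_\mu\|_p\le C\mu^{1/4}.\tag{13}$$

Choose a coordinate vector $\mathbf e$ such that $J$ gives positive weight to $\{y\cdot\mathbf e>0\}$. Layer $k$ is the set $\{x\cdot\mathbf e=k\}$, and $I_k$ is its indicator. We shall reveal the medium layer by layer, using three facts.

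First, changing the traps of one layer has no more effect than a bounded force on that layer. Let $B=\Gamma+2$, and let $\omega,\omega'$ differ only in layer $k$. Take a configuration that is $(a+BI_k)$-pinned in $\omega$ and round this layer down to the traps of $\omega'$. The result is $a$-pinned in $\omega'$. The same holds with the media exchanged, so

$$F(a-BI_k;\omega)\le F(a;\omega')\le F(a+BI_k;\omega).\tag{14}$$

Second, a force on layer $k$ can be traded for a small uniform force by tilting only the later layers. Let $\varphi(x)$ be the probability that the walk started at $x$ is stopped before it visits $\{x\cdot\mathbf e\le k\}$, with $\varphi=0$ on that set. Then $(\mu-\mathcal L)\varphi$ equals $\mu$ on the layers after $k$, equals a constant $-\sigma$ on layer $k$, and is nonpositive on the earlier layers.

To bound $\sigma$ we use Sparre Andersen's identity [18, Sec. XII.7] and the symmetry of $J$:

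$$\sum_{n\ge0}s^n\,\mathbb P(S_i\cdot\mathbf e\ge0\text{ for all }i\le n)=\exp\sum_{n\ge1}\frac{s^n}{n}\mathbb P(S_n\cdot\mathbf e\ge0)\ge(1-s)^{-1/2}.$$

Taking $s=1/(1+\mu)$ and multiplying by $1-s$ gives $\varphi\ge\sqrt{\mu/2}$ on all layers after $k$. Hence $\sigma\ge c\sqrt\mu$, and $\epsilon_\mu:=\mu/\sigma\le C\sqrt\mu$.

For $t\ge0$ the function $\phi=t\varphi/\sigma$ is nonnegative and satisfies $(\mu-\mathcal L)\phi\le\epsilon_\mu t-tI_k$. By (11),

$$u[f-a;\omega]\le u[f+\epsilon_\mu t-a-tI_k;\ \omega+\phi],$$

and so

$$F(a+tI_k;\ \omega+\phi)\le F(a;\omega)+\epsilon_\mu t.\tag{15}$$

Since $\phi$ vanishes on the layers up to $k$, this tilt preserves the conditional law of the medium given those layers.

Third, the influences of all the layers add up to at most one. To use this we introduce an auxiliary field $\eta=\sum_k\eta_kI_k$, where the $\eta_k$ are independent of each other and of the medium, with density $\frac12e^{-|t|}$. The function $F(\eta)$ is increasing and Lipschitz in the $\eta_k$. Raising finitely many of them by $s$ raises it by at most $s$. Almost surely, therefore,

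$$V_k:=\partial F(\eta)/\partial\eta_k\ge0,\qquad\sum_kV_k\le1.$$

For this density, an integration by parts and Hölder's inequality give, for any Lipschitz function $\Psi$,

$$\mathbb E|\Psi(\eta_k)-\Psi(0)|^p\le p^p\,\mathbb E|\Psi'(\eta_k)|^p.\tag{16}$$

Now let $\mathcal G_k$ be generated by the medium and the auxiliary field in the layers up to $k$. Then $F(\eta)-\mathbb EF(\eta)=\sum_{k\in\mathbb Z}\Delta_k$, where $\Delta_k=\mathbb E[F(\eta)|\mathcal G_k]-\mathbb E[F(\eta)|\mathcal G_{k-1}]$. Let $\Psi_k(t)$ be the mean of $F(\eta)$ given $\mathcal G_{k-1}$ and $\eta_k=t$. Equations (15) and (14) give

$$0\le\Psi_k'\le\epsilon_\mu,\qquad \Psi_k(\eta_k-B)\le\mathbb E[F(\eta)|\mathcal G_k]\le\Psi_k(\eta_k+B).$$

A shift by $B$ changes the density of $\eta_k$ by a factor of at most $e^B$. Using (16), we get

$$\mathbb E\big[|\Delta_k|^p\,\big|\,\mathcal G_{k-1}\big]\le C\,\mathbb E\big[|\Psi_k(\eta_k)-\Psi_k(0)|^p\,\big|\,\mathcal G_{k-1}\big]\le C\epsilon_\mu^{p-1}\,\mathbb E[V_k|\mathcal G_{k-1}].\tag{17}$$

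For $p\ge2$, any martingale differences $\Delta_k$ and any nonnegative variables $V_k$ satisfy [19, Theorems 21.1 and 16.1]

$$\mathbb E\Big|\sum\Delta_k\Big|^p\le C\,\mathbb E\Big(\sum\mathbb E[\Delta_k^2|\mathcal G_{k-1}]\Big)^{p/2}+C\sum\mathbb E|\Delta_k|^p,$$

$$\Big\|\sum\mathbb E[V_k|\mathcal G_{k-1}]\Big\|_{p/2}\le C\Big\|\sum V_k\Big\|_{p/2}.$$

Together with (17), applied with exponents 2 and $p$, these give

$$\mathbb E|F(\eta)-\mathbb EF(\eta)|^p\le C(\epsilon_\mu^{p/2}+\epsilon_\mu^{p-1})\le C\mu^{p/4}.$$

By (12), $F(\eta)$ has the law of $F(0)$ plus an independent centred variable. Jensen's inequality removes that variable and proves (13).

**The threshold.** Fix $0<\theta<1/4$. Let $\mu$ be small and $\mu'\in[\mu/2,2\mu]$. Consider $u=u[f_\mu]$ for the spring $\mu$. Each $\mu u_x$ has the law of $f_\mu-F(0)$, and $|\mu u_x|\le B$ by (10). By (13) and a union bound, with probability tending to 1 as $\mu\to0$, we have $|\mu u_x|\le\mu^\theta$ for all $|x|\le\mu^{-2/\beta}$.

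On this event $u$ is $a$-pinned for the spring $\mu'$, with

$$a_x=f_\mu-\mu^\theta-B\,\mathbf 1\{|x|>\mu^{-2/\beta}\}.$$

The lowest such configuration $u'$ therefore has $\mu'u'_0\le2\mu^\theta$. On the other hand, (9) and (11)–(13) give $\mu'u'_0\ge f_\mu-f_{\mu'}-2\mu^\theta-C\mu$, also with probability tending to 1. The two events intersect, so $f_\mu-f_{\mu'}\le C\mu^\theta$.

Exchanging $\mu$ and $\mu'$ and summing over dyadic scales shows that $f^*=\lim_{\mu\to0}f_\mu$ exists, with $|f_\mu-f^*|\le C\mu^\theta$. As $\theta<1/4$ was arbitrary, we obtain

$$\mathbb P\big(|\mu u_x[a]-G_\mu a(x)+f^*|>\mu^\theta\big)\le C\mu^p\tag{18}$$

for every $\theta<1/4$ and every $p$, uniformly in $x$ and in the nonrandom field $a$.

**Below the threshold.** For a site $x$ and a large integer $\lambda$, define $\mu$ by $\lambda=4\mu^{\theta-1}$ and set

$$W_y=\lambda+\rho(y-x),\qquad u=u[f^*-3\mu^\theta+\mu W].$$

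Call $(x,\lambda)$ *good* if $u\ge0$ everywhere and $u_x\le\lambda-1$.

At each site $y$, (18) gives $G_\mu W(y)-\lambda\le u_y\le G_\mu W(y)-\lambda/2$, except with probability $C\mu^p$. The lower bound is nonnegative. At $y=x$ the upper bound is at most $\lambda/2+C\mu^{-1/2}\le\lambda-1$. Moreover (9) and (10) always give $u_y\ge\rho(y-x)-C/\mu$, so only $C\mu^{-D}$ sites need to be checked. Hence $(x,\lambda)$ is good except with probability $C\lambda^{-p}$, for every $p$.

Now drive the front at $f=f^*-\delta$, with finite $N$. Suppose that at some time $h_0>w$, where $w\ge C\delta^{-(1-\theta)/\theta}$. Let $x$ maximize $h_x-\rho(x)$ at that time, and put $\lambda=\lceil h_x\rceil$. Then

$$\lambda>w+\rho(x),\qquad h\le W,\qquad 3\mu^\theta\le\delta.$$

If $(x,\lambda)$ were good, the front would have started below $u$ and passed it at $x$. Just before the first passing jump, say at $y$, we would have $h\le u$ and $h_y=u_y\le W_y$. Then

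$$z_y(h)\ge z_y(u)\ge f^*-3\mu^\theta+\mu(W_y-u_y)\ge f,$$

so this jump is impossible. Thus $(x,\lambda)$ is not good. Summing over all pairs with $\lambda>w+\rho(x)$, and letting time and $N$ go to infinity, gives

$$\mathbb P(A_\delta>w)\le Cw^{-p}\qquad\text{for }w\ge C\delta^{-(1-\theta)/\theta}\text{ and every }p.$$

Taking $\theta$ close to $1/4$ proves (6).

By the Borel–Cantelli lemma the final configuration is $O(1+\rho)$. It is $f$-stable, since an unstable site would jump again. By (5) it is the lowest nonnegative $f$-stable configuration, so it depends only on the traps at nonnegative heights.

**Above the threshold.** Let $g=f^*+\delta$. We prove, for any rate function $r$, that almost surely

$$\liminf_{t\to\infty}h_0(t)/t\ge c\,\delta^Kr_0,\qquad r_0=\inf_{z<g}r(z).\tag{19}$$

This contains (7). The argument adapts the idea of blocked boxes from [9].

For a site $x$ and integers $j,n$, let

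$$W_y=j-\rho(y-x),\qquad Q=\{(y,s):|y-x|\le n,\ |s-j|\le n\}.$$

Call $(x,j)$ *$n$-blocked* if some real function $h\ge W$ has $h_x<j+1$ and is $g$-stable at every $y$ with $(y,h_y)\in Q$. This event depends only on the traps in $Q$. We claim that its probability is at most $Cn^{-p}$, for every $p$ and all $n\ge n_0=\lceil C\delta^{-15/\beta}\rceil$.

Take $\theta=1/5$ and $\mu=n^{-\beta/3}$, so that $3\mu^\theta\le\delta$. With a large constant $C_1$, set

$$\bar a=f^*+3\mu^\theta+\mu W,\qquad\bar u=u[\bar a],\qquad a_y=\bar a_y-C_1\mu^{-1}\mathbf 1\{|y-x|>n\}.$$

By (9) and (10), $|\bar u-W|\le C/\mu$. Given a blocking function $h$, let $h'$ be $\min(h,\bar u)$ rounded down to traps. Then $|h'-W|\le C/\mu$ as well. We check that $h'$ is $a$-pinned.

* If $|y-x|>n$, then $z_y(h')\ge-C/\mu$, which gives (8) when $C_1$ is large.
* If $|y-x|\le n$ and $h_y\ge\bar u_y$, then (8) follows from (5), by comparison with $\bar u$.
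* If $|y-x|\le n$ and $h_y<\bar u_y$, then $|h_y-j|\le n^{1/2}+Cn^{1/3}\le n$. So $h_y$ is a trap, and $z_y(h')\ge z_y(h)\ge g\ge a_y-\mu h'_y$.

Blocking thus implies $u_x[a]<j+1$. But (9) gives

$$G_\mu a(x)\ge f^*+3\mu^\theta+\mu j-C\mu^{1/2}-C\mu^{-2}n^{-\beta},$$

and $\mu^{-2}n^{-\beta}=\mu$. By (18), $u_x[a]\ge j+1$ except with probability $C\mu^p$. This proves the claim.

To estimate times we use an equivalent description of the motion at finite $N$. Each trap carries an independent unit exponential *cost*, and a site leaves the trap when the time integral of its rate reaches that cost. The total cost in $Q$ has $L^p$ norm at most $Cn^{d+1}$. Call $(x,j)$ *$n$-bad* if it is $n$-blocked or if this total exceeds $n^{d+2}$. This event too has probability at most $Cn^{-p}$. Let $n(x,j)$ be the first of the scales $n_0,2n_0,4n_0,\dots$ at which $(x,j)$ is not bad.

Let $t(x,j)$ be the first time at which $h_x\ge j$. It is zero for $j\le0$. While $h\ge W$ and $h_x<j+1$, a box that is not blocked contains a site with $z<g$, and this site pays its cost at rate at least $r_0$. Provided $N$ is large enough to cover the box,

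$$t(x,j+1)\le\max_yt\big(y,\,j-\lfloor\rho(y-x)\rfloor\big)+n(x,j)^{d+2}/r_0.\tag{20}$$

Fix a large integer $H$ and put $(x_0,j_0)=(0,H)$. A *chain* is a sequence $(x_i,j_i)_{1\le i\le l}$ with $0\le j_i<j_{i-1}$ and $\rho(x_i-x_{i-1})\le j_{i-1}-j_i$. Iterating (20) gives

$$r_0\,t(0,H)\le\max_{\rm chains}\sum_in(x_i,j_i)^{d+2}.$$

A subsequence of a chain is a chain. By the inequality of arithmetic and geometric means, the number of chains of length $l$ is at most

$$\binom Hl\big[3^d(H/l)^D\big]^l\le\big[C(H/l)^{D+1}\big]^l.$$

Consider a scale $n\le n_1:=H^{1/(2d+8)}$ and put $l=\lceil Hn^{-d-4}\rceil\ge\sqrt H$. A chain with $3nl$ points that are $n$-bad contains $l$ of them whose heights differ by at least $3n$. Their boxes are separated vertically by at least $n$. By mixing, $l$ given points of this kind are all $n$-bad with probability at most $(Cn^{-p})^l$. The probability that such a chain exists is therefore at most

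$$\big[Cn^{(D+1)(d+4)-p}\big]^l\le2^{-\sqrt H},$$

once $p$, and then the constant in $n_0$, are chosen large.

At most $CH^{D+1}$ points belong to chains. At the first scale above $n_1$, none of them is bad, except with probability $CH^{-2}$. In particular a finite $N$ covers all the boxes needed. Altogether, for large $H$ and with probability at least $1-CH^{-2}$,

$$r_0\,t(0,H)\le Hn_0^{d+2}+\sum_{n=2^in_0\le n_1}(2n)^{d+2}\cdot6Hn^{-d-3}\le CHn_0^{d+2}.$$

The infinite front is faster, so it obeys the same estimate. The Borel–Cantelli lemma gives (19) and completes the proof of Theorem 1.

## 3 From the threshold to activated dynamics

At temperature $T$ every site may jump, at the rate

$$r(z)=\min\big(1,\ e^{-(z-f)/T}\big).\tag{21}$$

Let $\underline v$ and $\overline v$ be the lower and upper limits of $\mathbb Eh_0(t)/t$ as $t\to\infty$. Let $\kappa$ be the exponent of the distance travelled at zero temperature:

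$$\kappa=\inf\Big\{k\ge0:\ \sup_{\delta\le1/2}\delta^k\|A_\delta\|_p<\infty\ \text{ for every }p\Big\}.$$

Theorem 1 gives $\kappa\le3$.

**Theorem 2.** *For every $\varepsilon>0$, uniformly in $f\le f^*$ and $0<T\le1/2$,*

$$c\,T^K\,e^{-(f^*-f)/T}\ \le\ \underline v\ \le\ \overline v\ \le\ C\,T^{-\kappa-\varepsilon}\,e^{-(f^*-f)/T}.\tag{22}$$

The lower bound follows from (19) with $\delta=T$ and Fatou's lemma. For the upper bound we cut time into windows of the order of the Arrhenius time, and show that the advance in one window is controlled by $A_T$, the distance travelled at zero temperature under the force $f^*-T$. We work at finite $N$, with bounds that do not depend on $N$.

**Thermal noise as a static force.** Put $c_J=\sum_yJ(y)\rho(y)$, so that $\mathcal L\rho\le c_J$, and let

$$\tau=\exp\big[(f^*-f)/T-2c_J-3\big].$$

Let $m_y$ be the smallest Poisson mark of site $y$ in the window $(k\tau,(k+1)\tau]$. The variables $\xi_y=-\ln(\tau m_y)$ are independent standard Gumbel variables, with mean $0.577\ldots$

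By (5), during this window the front cannot pass a configuration $\hat h\ge h(k\tau)$ that has $r(z_y(\hat h))\le m_y$ for all $y$. A sufficient condition is $z_y(\hat h)\ge f-T\ln m_y$, that is,

$$z_y(\hat h)\ge f^*-T-T(2c_J+2-\xi_y)\quad\text{for all }y.\tag{23}$$

The noise in (23) does not depend on height, so a tilt can remove it. Define

$$\chi_y=\mathbf E\,\sup_{n\ge0}\sum_{i<n}(\xi_{y+S_i}-2),$$

where $\mathbf E$ averages over the unstopped walk only. A similar representation is used for divisible sandpiles in [20]. Restricting the supremum to $n=0$ and to $n\ge1$ gives, respectively,

$$\chi\ge0,\qquad\mathcal L\chi\le2-\xi.\tag{24}$$

We check that $\chi_0$ has all moments. Let $\ell_y$ be the number of visits to $y$ before time $n$, and let $Z_n=\sum_y\ell_y(\xi_y-\mathbb E\xi_y)$. Any nondegenerate walk has $\mathbb P(S_i=0)\le Ci^{-1/2}$, and the Markov property gives $\mathbb E\ell_0^q\le q!\,(\mathbb E\ell_0)^q$ for integer $q$. Hence

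$$\Big\|\sum_y\ell_y^2\Big\|_q\le2n\|\ell_0\|_q\le C_qn^{3/2}.$$

Given the walk, $Z_n$ is a sum of independent centred terms, and its $L^q$ norm is at most $C_q(\sum_y\ell_y^2)^{1/2}$. So $\|Z_n\|_q\le C_qn^{3/4}$. With $q=12p$ we obtain $\mathbb E(Z_n-n)_+^p\le n^{p-q}\,\mathbb E|Z_n|^q\le Cn^{-2p}$, and therefore

$$\|\chi_0\|_p\le\sum_{n\ge1}\|(Z_n-n)_+\|_p<\infty.$$

Being stationary, $\chi$ is then almost surely $O(1+\rho)$.

**The advance in one window.** The front is rough, so we measure its advance from an upper envelope:

$$\psi_k(x)=\sup_y\big[h_y(k\tau)-T\rho(y-x)\big],\qquad Y_k(x)=h_x((k+1)\tau)-\psi_k(x).$$

Fix $x$ and $w\ge1$. Condition on the history up to time $k\tau$ and on the marks of the next window, and set

$$\phi_y=\psi_k(x)+w+2T\rho(y-x)+T\chi_y.$$

By (24) and the definition of $\psi_k$,

$$\mathcal L\phi\le T(2c_J+2-\xi),\qquad\phi_y\ge h_y(k\tau)+w+T\rho(y-x).$$

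By mixing, the medium above $\phi$ differs in total variation from a stationary one by at most

$$C\sum_ye^{-c(w+T\rho(y))}\le CT^{-D}e^{-cw}.$$

In a stationary medium $\omega$, take the lowest nonnegative $(f^*-T)$-stable configuration of $\omega-\phi$ and add $\phi$ to it. The resulting configuration $\hat h$ depends only on the traps at or above $\phi$. It satisfies $z(\hat h)\ge f^*-T-\mathcal L\phi$, hence (23). By the tilt symmetry, $\hat h_x-\phi_x$ has the law of $A_T$. Consequently

$$\mathbb P\big(Y_k(x)>3w\mid\text{history}\big)\le\mathbb P(A_T>w)+\mathbb P(T\chi_0>w)+CT^{-D}e^{-cw}.$$

Fix $p>2D+1$ and put $M=1+\mathbb EA_T^p$. For all $w\ge1$ we have shown that

$$\mathbb P\big(Y_k(x)>w\mid\text{history up to }k\tau\big)\le\pi(w):=CT^{-D}Mw^{-p}.\tag{25}$$

**Summing over windows.** By definition, $\psi_{k+1}(x)=\sup_y[\psi_k(y)+Y_k(y)-T\rho(y-x)]$ and $\psi_0\le1$. Hence

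$$h_0(n\tau)\le1+\sup\sum_{k<n}\big[Y_k(y_k)-T\rho(y_{k+1}-y_k)\big],$$

where the supremum is over paths $y_0,\dots,y_n$ with $y_n=0$.

Take $w_0\ge1$, and set $w_i=2^iw_0$ and $s_i=2^{-i-1}T/w_i$ for $i\ge0$. We have $Y\le w_0+\sum_iw_i\mathbf 1\{Y>w_i\}$ and $\sum_iw_is_i=T$. It follows that $h_0(n\tau)\le1+nw_0+\sum_iw_iR_i$, where

$$R_i=\sup\sum_{k<n}\big[\mathbf 1\{Y_k(y_k)>w_i\}-s_i\,\rho(y_{k+1}-y_k)\big]\ge0.$$

Along a path, keep only the endpoint and the points where the indicator equals 1. Since $\rho$ is subadditive, this does not increase the penalty. We bound $e^{R_i}$ by the sum over all choices of times and positions for these points. The times are distinct, so (25) applies to them successively, and

$$\mathbb Ee^{R_i}\le\sum_{l=0}^n\binom nl\Big[e\,\pi(w_i)\sum_ye^{-s_i\rho(y)}\Big]^l\le\exp\big[Cn\,\pi(w_i)\,s_i^{-D}\big].$$

Jensen's inequality gives $\mathbb ER_i\le Cn\,\pi(w_i)s_i^{-D}$. Letting $N$ and then $n$ go to infinity, we obtain

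$$\tau\overline v\le w_0+CT^{-2D}Mw_0^{1+D-p}\sum_{i\ge0}2^{i(1+2D-p)}.$$

The series converges. The choice $w_0^{p-D}=T^{-2D}M$ yields

$$\overline v\le C\Big[T^{-2D}\big(1+\mathbb EA_T^p\big)\Big]^{1/(p-D)}e^{-(f^*-f)/T}.\tag{26}$$

Finally $\mathbb EA_T^p\le CT^{-(\kappa+\varepsilon/2)p}$ by the definition of $\kappa$. Taking $p$ large proves Theorem 2, and with it Eq. (2).

The result extends to the barriers $(z-f)_+^\alpha$ with $\alpha\ge1$ considered in [4,5]. For fixed $f<f^*$ and small $T$, Eq. (22) then holds with $(f^*-f)^\alpha$ in the exponential and with constants depending on $f$ and $\alpha$. The lower bound again follows from (19). For the upper bound, replace the convex barrier by its tangent at $z=f^*$. This bounds the rate by one of the form (21), with a shifted force and a temperature proportional to $T$.

We now compare Eq. (22) with Eq. (1). In terms of the roughness exponent $\zeta$, the exponent of [2] is $\nu=\zeta/(2-\zeta)\simeq1.7$ for a Laplacian line and $\nu=\zeta/(1-\zeta)\simeq0.5$ for a crack front. In the usual scaling picture, a front driven at $f^*-\delta$ stops after a distance $\ell^\zeta$, with $\ell\sim\delta^{-1/(2-\zeta)}$ and $\ell\sim\delta^{-1/(1-\zeta)}$ respectively. In both cases this means $\kappa=\nu$. We have not proved this identification, and neither theorem uses it. If it holds, the prefactor of an infinite front is at most $T^{-\nu-o(1)}$, one power of $T$ smaller than in Eq. (1). This does not conflict with the simulations of [2], which time the activation of the single weakest site of a finite front. A prefactor exponent of modulus 1.7 was fitted for long Laplacian lines in [4], so we claim no priority for that value.

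The activation energy $f^*-f$ is exact, but the exponent of the prefactor remains undetermined. The value of $K$ is crude, and we have proved neither a lower bound matching $T^{-\kappa}$ nor the equality $\underline v=\overline v$. The results also concern forward jumps of single sites. They show that, however long the front, such jumps cannot produce the diverging barriers of the stretched exponential creep law at small force [21].

## References

[1] D. S. Fisher, Phys. Rep. **301**, 113 (1998).

[2] R. Skoe, D. Vandembroucq and S. Roux, *Front propagation in random media: From extremal to activated dynamics*, arXiv:cond-mat/0203158 (2002).

[3] D. Vandembroucq, R. Skoe and S. Roux, Phys. Rev. E **70**, 051101 (2004).

[4] V. H. Purrello, J. L. Iguain, A. B. Kolton and E. A. Jagla, Phys. Rev. E **96**, 022112 (2017).

[5] T. W. J. de Geus, A. Rosso and M. Wyart, Phys. Rev. E **111**, L013503 (2025).

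[6] G. Russo, E. E. Ferrero, A. B. Kolton, A. Rosso and D. Vandembroucq, arXiv:2604.17600 (2026).

[7] N. Dirr, P. W. Dondl and M. Scheutzow, *Pinning of interfaces in random media*, arXiv:0911.4254.

[8] P. W. Dondl and M. Scheutzow, *Ballistic and sub-ballistic motion of interfaces in a field of random obstacles*, arXiv:1407.7379.

[9] T. Bodineau and A. Teixeira, *Interface motion in random media*, arXiv:1311.5138.

[10] J. Fischer and J. Ingmanns, arXiv:2611.32724 (2026).

[11] A. A. Middleton, Phys. Rev. Lett. **68**, 670 (1992).

[12] O. Narayan and D. S. Fisher, Phys. Rev. B **48**, 7030 (1993).

[13] B. Dembin, D. Elboim, D. Hadas and R. Peled, *Minimal surfaces in random environment*, preprint (2024).

[14] A. Rosso, P. Le Doussal and K. J. Wiese, Phys. Rev. B **75**, 220201 (2007).

[15] H. Kesten, Ann. Appl. Probab. **3**, 296 (1993).

[16] J. B. Martin, Stochastic Process. Appl. **98**, 43 (2002).

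[17] S. Asmussen, *Applied Probability and Queues*, 2nd ed., Springer (2003).

[18] W. Feller, *An Introduction to Probability Theory and Its Applications*, Vol. II, 2nd ed., Wiley (1971).

[19] D. L. Burkholder, Ann. Probab. **1**, 19 (1973).

[20] A. Bou-Rabee, Y. Peres and E. Sava-Huss, *Divisible sandpiles via random walks in random scenery*, preprint.

[21] P. Chauve, T. Giamarchi and P. Le Doussal, Phys. Rev. B **62**, 6241 (2000).
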